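# Dark Solitons in Power-Law Traps: A Proof of the Law of Motion through Turning Points and Collisions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study dark solitons of the one-dimensional Gross–Pitaevskii equation in the traps $U_zz^{2\ell}$ produced by Laguerre–Gaussian beams. For every $\ell\ge1$ we prove that, in the Thomas–Fermi limit, the solitons are transported like independent particles of twice the atomic mass. The only assumption is that the excitation energy is small compared with the energy of the condensate. The number of solitons may diverge, they may collide or become black, and sound may carry as much energy as they do. We obtain asymptotic multisoliton solutions for every $\ell$, valid for a number of oscillations that grows as a power of the condensate size. We also determine the solitons released by a narrow barrier. Raising $\ell$ makes collisions rarer for slow soliton pairs, as reported in simulations, but more frequent for fast pairs.

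## I. INTRODUCTION

An elongated Bose–Einstein condensate with repulsive interactions supports dark solitons, which are density notches carrying a phase step. They have been created in the laboratory and seen to oscillate and collide [1,2]. Crossed Laguerre–Gaussian beams offer a way to control this motion, since their azimuthal index $\ell$ sets the exponent of a power-law trap [3].

Célanie, Delisle and Jaouadi [4] simulated the solitons released by a barrier in such traps. They found that the number of solitons does not change with the trap strength, that collisions occur away from the centre when $\ell>1$, and that collisions become rarer as $\ell$ grows. Their analytical construction is limited to $\ell=1$. For their two-dimensional model, they leave multisoliton solutions with $\ell\ne1$ as an open problem.

The expected law of motion in one dimension is $2m\ddot z=-V_{1D}'(z)$. It was derived formally by Busch and Anglin [5] and by Konotop and Pitaevskii [6], and applied to polynomial traps in [7]. Radiative corrections [8], soliton interactions [9] and kinetic equations [10,11] have also been obtained formally. Rigorous work with a scalar potential concerns stationary solitons, their spectra, and periodic solutions close to them [12,13].

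The closest dynamical theorem known to us is that of Holmer and Malik [14]. It treats one grey soliton, with small radiation, in a field coupled to the momentum density, which leaves the background uniform. It holds for logarithmically long slow times and stops before the soliton becomes black. Its error bounds are sharper than ours, but it does not apply to a trap, where the background varies and the soliton is black at every turning point.

In this paper we prove the law of motion in the trap itself. Let $\epsilon$ be the ratio of the healing length to the condensate radius, and let $M$ bound the excitation energy in soliton units. Theorem 1 shows that the phase-space distribution of solitons follows the Newtonian flow with error $O(M(\epsilon M)^{1/7})$, with a constant that grows polynomially in slow time. Theorem 2 constructs $N$-soliton solutions for every $\ell$ and shows that their collisions are asymptotically elastic. Theorem 3 treats barrier removal.

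Several ideas come from earlier work. We use the Zakharov–Shabat operator [15], whose spectrum is known to drift in a linear potential [16]. Locating quasiparticles by Lax eigenvectors was proposed in [17]. For the Toda lattice in thermal equilibrium, Aggarwal [18] derived their motion from the exponential tails of these eigenvectors; see [19] for a different approach to KdV solitons. Local conservation laws built from diagonal kernels appear in [20], and our pairing of two conservation laws is of div–curl type [21]. The new step is a deterministic identification of the soliton current in a nonintegrable equation, using only the energy bound.

Section II presents the model. Section III reduces it to a kinetic equation. Section IV treats multisoliton solutions and barrier removal, and Section V concludes.

## II. THE MODEL

### A. Shaped traps

We start from the one-dimensional equation of [4], with $V_{1D}=U_zz^{2\ell}$, $\ell$ a positive integer, and positive scattering length. Given a chemical potential $\mu$, put

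$$\xi=\hbar/\sqrt{m\mu},\qquad R_{TF}=(\mu/U_z)^{1/2\ell},\qquad \epsilon=\xi/R_{TF}.$$

In units of $\xi$, $\hbar/\mu$ and the central Thomas–Fermi density, the equation reads

$$i\psi_t=-\tfrac12\psi_{xx}+P\psi,\qquad P=|\psi|^2+V(\epsilon x)-1,\qquad V(X)=X^{2\ell}.\tag{1}$$

We take Schwartz initial data, for which the solution is global and remains Schwartz. With $n(x)=(1-V(\epsilon x))_+$, the excitation energy is

$$E=\int h\,dx,\qquad h=\tfrac12|\psi_x|^2+\tfrac12(|\psi|^2-n)^2+(V(\epsilon x)-1)_+|\psi|^2.\tag{2}$$

It differs from the Hamiltonian by a constant and is therefore conserved. The interaction energy of the whole condensate is of order $1/\epsilon$.

On a uniform background of density $\kappa^2+v^2$, the soliton of velocity $v$ has energy $\frac43\kappa^3$ and profile

$$u_{\kappa,v}(x)=\kappa\tanh\kappa x+iv.$$

We use the slow variables $X=\epsilon x$ and $T=\epsilon t$. Let $S_T$ be the flow of

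$$\frac{dX}{dT}=\lambda,\qquad \frac{d\lambda}{dT}=-\tfrac12V'(X).\tag{3}$$

It conserves $\lambda^2+V(X)$, so it preserves the subsonic region $\Omega=\{(X,\lambda):\lambda^2+V(X)<1\}$.

### B. The soliton distribution

With $\sigma_j$ the Pauli matrices, consider the self-adjoint operator

$$L=L[\psi]=-i\sigma_3\partial_x+Q,\qquad Q=\begin{pmatrix}0&\psi\\ \bar\psi&0\end{pmatrix}.$$

For Schwartz $\psi$ it has a complete family of bounded scattering states $\phi_\pm(x,\lambda)$, $\lambda\in\mathbb R$, normalized to a delta function in $\lambda$. For real, bounded, compactly supported $f$, the kernel of $f(L)$ on the diagonal and its trace are

$$\Gamma_f(x)=\sum_\pm\int f(\lambda)\phi_\pm\phi_\pm^*\,d\lambda,\qquad \varrho_f(x)=\operatorname{tr}\Gamma_f(x).$$

Let $\Pi_f:L^2\to\mathbb C^2$ be the map $G\mapsto(f(L)G)(x)$. Then $\Gamma_{fg}=\Pi_f\Pi_g^*$, and this formula defines $\Gamma_f$ for any bounded potential.

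The *soliton distribution* is the local density of states restricted to $\Omega$:

$$\nu_T(\varphi)=\sum_\pm\iint\varphi(\epsilon x,\lambda)\,|\phi_\pm(x,\lambda)|^2\,dx\,d\lambda\quad\text{at }t=T/\epsilon.\tag{4}$$

The operator $L[u_{\kappa,v}]$ has the eigenvalue $v$, with eigenfunction $\operatorname{sech}(\kappa x)(i,1)^{\mathsf T}$. Accordingly, Section IV shows that a soliton at $X$ with velocity $v$ contributes a unit mass at $(X,v)$.

We need two facts about $L$. First, $e^{isL}$ propagates supports at speed at most one, whatever the potential. Second, expanding the commutator and using (1) gives

$$L_t=[B,L]-\tfrac\epsilon2V'(\epsilon x),\qquad B=i\sigma_3\partial_x^2-Q\partial_x-\tfrac12Q_x-\tfrac i2P\sigma_3.\tag{5}$$

The last term of the first equation is the force in (3). The difficulty is to show that $\lambda$ is also the velocity.

## III. KINETIC REDUCTION

Assume that $E\le M$, where $M\ge1$ and $\epsilon M$ is small. Fix compact intervals $K\subset\operatorname{int}K'$ and numbers $0<\Lambda'<\Lambda$ and $c>0$ such that

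$$1-V-\Lambda^2\ge16c^2\quad\text{on }K'.$$

The interiors of such rectangles $K\times[-\Lambda',\Lambda']$ cover $\Omega$. Constants $C$ may depend on these choices and on $\ell$, but not on $\epsilon$, $M$, $t$ or $\psi$.

### A. Local bounds

Define

$$H(x)=\epsilon^2+\int e^{-c|x-s|}h(s)\,ds,\qquad A=(1+H)^{1/3}.$$

Then

$$H(s)\le e^{c|s-x|}H(x),\qquad \int_{|\epsilon x|\le1}H\,dx\le CM,\qquad |\psi|\le CA.\tag{6}$$

The last bound follows from $|\psi(x)|^3\le\int_{x-1}^x(|\psi|^3+3|\psi|^2|\psi'|)$.

Every spinor $G$ satisfies $|G'|\le|LG|+|\psi||G|$. Hence

$$|G(x)|^2\le\int_{x-1}^x\big(|G|^2+2|G||G'|\big)\le CA(x)\int_{x-1}^x\big(|G|^2+|LG|^2\big).\tag{7}$$

Write $\varrho$ for the density $\varrho_f$ with $f=1_{[-\Lambda,\Lambda]}$. Applying (7) to $\Pi_f$ gives $\varrho\le CA$ on the whole line.

For $\epsilon x\in K'$, let $\psi^x$ be a complex number of modulus $\sqrt{n(x)}$ closest to $\psi(x)$. The Sobolev inequality for $|\psi|-\sqrt n$ on a unit interval gives $|\psi(x)-\psi^x|^2\le CH(x)$. By Cauchy–Schwarz, $|\psi(s)-\psi(x)|^2\le2|s-x|e^{c|s-x|}H(x)$. Therefore

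$$|\psi(s)-\psi^x|\le Ce^{c|s-x|}\sqrt{H(x)}\qquad(s\in\mathbb R).\tag{8}$$

Let $L^x$ be the operator with constant potential $\psi^x$. For $|\lambda|\le\Lambda$, the resolvent

$$(L^x-\lambda)^{-1}=(L^x+\lambda)(-\partial^2+n(x)-\lambda^2)^{-1}$$

has a kernel bounded by $Ce^{-4c|s-s'|}$. A bounded solution of $L\phi=\lambda\phi$ satisfies $\phi=-(L^x-\lambda)^{-1}(L-L^x)\phi$. We evaluate this at $x$, use (8) and Cauchy–Schwarz, and sum over scattering states:

$$\varrho(x)\le CH(x)\int e^{-3c|x-s|}\varrho(s)\,ds.$$

Inserting $\varrho\le CA$ and (6) gives $\varrho\le CHA$ for $\epsilon x\in K'$. Inserting this improved bound gives $\varrho\le CH^2A$ for $\epsilon x\in K$, because the points with $\epsilon s\notin K'$ contribute at most $C\epsilon^2A(x)$ to the integral. Treating $H\le1$ and $H\ge1$ separately, we obtain

$$\varrho\le CH^2,\qquad A\varrho+A^{3/2}\sqrt\varrho\le CH\qquad(\epsilon x\in K).\tag{9}$$

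In particular, $\nu_T$ has mass $O(M)$ on compact subsets of $\Omega$.

### B. Balance law

For $\epsilon\le\delta\le1$, we say that a smooth $f$ has *scale* $\delta$ if it is supported in an interval of length at most $2\delta$ inside $[-\Lambda',\Lambda']$ and $|f^{(j)}|\le C\delta^{-j}$ for $j\le2\ell+4$. Writing $f(\lambda)=\int\hat f(s)e^{is\lambda}ds$, we then have $|\hat f(s)|\le C\delta(1+\delta|s|)^{-2\ell-4}$.

The derivative of $f(L)$ in the direction $\omega$ is

$$Df[\omega]=i\int\hat f(s)\int_0^se^{i\tau L}\,\omega\,e^{i(s-\tau)L}\,d\tau\,ds.$$

It obeys the Leibniz rule in $f$, and $Df[1]=f'(L)$. The group $e^{isL}$ preserves Schwartz space with polynomial bounds in $s$. On that space, (5) and Duhamel's formula give

$$\partial_tf(L)=[B,f(L)]-\tfrac\epsilon2Df[V'(\epsilon\,\cdot)].\tag{10}$$

Let $F(x,y)$ be the smooth kernel of $f(L)$. The trace of the commutator on the diagonal is

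$$\frac{d}{dx}\operatorname{tr}\big[i\sigma_3(F_x-F_y)-QF\big]_{y=x}.$$

The kernel of $Lf(L)$ equals both $-i\sigma_3F_x+Q(x)F$ and $iF_y\sigma_3+FQ(y)$. The expression above is therefore $-\partial_xJ_f$, where

$$J_f=2\varrho_{\lambda f}-\operatorname{tr}(Q\Gamma_f),\qquad |J_f|\le CA\varrho_{|f|}.\tag{11}$$

For the last term of (10), fix $x$ with $\epsilon x\in K$ and put $\omega(y)=V'(\epsilon y)-V'(\epsilon x)$. Finite propagation speed gives

$$\|1_{[x-1,x]}Df[\omega]\|\le C\epsilon\int|\hat f(s)|(1+|s|)^2(1+\epsilon|s|)^{2\ell}ds\le C\epsilon\delta^{-2}.$$

The same bound holds for $L\,Df[\omega]=D(\lambda f)[\omega]-\omega f(L)$. By (7), the map $G\mapsto(Df[\omega]G)(x)$ has norm at most $C\epsilon\delta^{-2}\sqrt A$.

Fix a smooth $g$, supported in $[-\Lambda,\Lambda]$ and equal to one on $[-\Lambda',\Lambda']$. The preceding bound holds for $g$ with $\delta=1$. Moreover,

$$Df[\omega]=Df[\omega]g(L)+f(L)Dg[\omega],\qquad \|\Pi_f\|+\|\Pi_g\|\le C\sqrt\varrho.$$

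The kernel of $Df[\omega]$ at $(x,x)$ is thus $O(\epsilon\delta^{-2}\sqrt{A\varrho})$. By (9),

$$\partial_t\varrho_f+\partial_xJ_f+\tfrac\epsilon2V'(\epsilon x)\varrho_{f'}=O(\epsilon^2\delta^{-2}H)\qquad(\epsilon x\in K).\tag{12}$$

It remains to replace $J_f$ by $\varrho_{\lambda f}$. This fails pointwise during collisions, and we will prove it on average.

### C. A second conserved density

Let $z=\lambda_0+i\delta$ with $|\lambda_0|\le\Lambda$ and $\epsilon\le\delta\le1$. Let $\Phi$ be the Jost solution of $L\Phi=z\Phi$ that behaves as $(0,e^{-izx})^{\mathsf T}$ at $-\infty$. Define

$$I=\int_{-\infty}^x|\Phi|^2,\qquad k=\frac{|\Phi|^2}{I},\qquad \langle Q\rangle=\frac{\Phi^*Q\Phi}{|\Phi|^2},\qquad w=2\lambda_0-\langle Q\rangle.$$

Green's identity reads

$$(\Phi^*\sigma_3G)'=i\Phi^*(L-\bar z)G.\tag{13}$$

Taking $G=\Phi$ gives $W:=\Phi^*\sigma_3\Phi=-2\delta I$. Since $|W|\le|\Phi|^2$, this and (7) give

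$$2\delta\le k\le CA.\tag{14}$$

We now establish three properties of the density $k$ and the velocity $w$, for $\epsilon x\in K'$.

#### 1. Approximate conservation

Put $\Xi=\Phi_t-B\Phi$. By (5), $(L-z)\Xi=\frac\epsilon2V'\Phi$. We also have

$$B\Phi=-z\Phi_x+\tfrac12(Q_x-iP\sigma_3)\Phi,\qquad \Phi_x=i\sigma_3(z-Q)\Phi.$$

Since $\sigma_3Q_x$ is anti-Hermitian, it follows that $W_t=2\delta w|\Phi|^2+2\operatorname{Re}\Phi^*\sigma_3\Xi$. As $k=W_x/W$,

$$k_t+(kw)_x=\partial_x\frac{2\operatorname{Re}\Phi^*\sigma_3\Xi}{W}=-\frac{8\delta}{W^2}\operatorname{Re}\big[\bar\Phi_1\bar\Phi_2\det(\Phi,\Xi)\big].$$

The second equality uses $(\operatorname{Re}\Phi^*\sigma_3\Xi)'=-2\delta\operatorname{Re}\Phi^*\Xi$, which follows from (13), and the identity

$$W\Phi^*\Xi-|\Phi|^2\Phi^*\sigma_3\Xi=2\bar\Phi_1\bar\Phi_2\det(\Phi,\Xi).$$

The Wronskian vanishes at $-\infty$, so the equation for $\Xi$ gives

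$$\det(\Phi,\Xi)=-i\epsilon\int_{-\infty}^xV'(\epsilon s)\Phi_1\Phi_2\,ds.$$

By (14), $I(s)\le e^{-2\delta(x-s)}I(x)$ for $s\le x$. Since $V'$ is a polynomial and $\delta\ge\epsilon$, the Wronskian is $O(\epsilon I)$. Hence

$$|k_t+(kw)_x|\le C\epsilon k/\delta.\tag{15}$$

#### 2. Values where the energy is small

Put $\kappa=\sqrt{n(x)-\lambda_0^2}\ge4c$. With $x$ fixed, let $\mathcal U=i\sigma_3(\lambda_0-Q^x)$, where $Q^x$ is built from $\psi^x$. Then $\mathcal U^2=\kappa^2$. By (8),

$$\Phi'(s)=(\mathcal U+\Delta(s))\Phi(s),\qquad |\Delta(s)|\le Ce^{c|s-x|}\big(\delta+\sqrt{H(x)}\big).$$

The vector $\Theta=(\mathcal U-\kappa)\Phi$ solves $\Theta'=-\kappa\Theta+(\mathcal U-\kappa)\Delta\Phi$. Integration from $-\infty$ and Cauchy–Schwarz give $|\Theta(x)|\le C(\delta+\sqrt H)\sqrt I$. At the point $x$ we therefore have

$$|\Phi'-\kappa\Phi|\le C(\delta+\sqrt H)(1+k^{-1/2})|\Phi|.$$

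Now $(w-\lambda_0)|\Phi|^2=\operatorname{Im}\Phi^*\sigma_3(\Phi'-\kappa\Phi)$ and $(\log|\Phi|^2)_x=(\log k)_x+k$. With (14), this yields

$$k|w-\lambda_0|\le CA(\delta+\sqrt H),\qquad |(\log k)_x+k-2\kappa|\le C\,\frac{\delta+\sqrt H}{\sqrt\delta}.\tag{16}$$

#### 3. Comparison with the soliton current

Let $0\le f\le C$ be supported in $[\lambda_0-\delta,\lambda_0+\delta]\cap[-\Lambda,\Lambda]$, and put $\mathbf e=\sigma_3\Phi(x)/|\Phi(x)|$. Integrate (13) over $(-\infty,x)$ with $G=\sqrt f(L)G_0$ and $\|G_0\|_2=1$. This gives $|\Phi^*\sigma_3G|(x)\le C\delta\sqrt I$. Taking the supremum over $G_0$,

$$\mathbf e^*\Gamma_f\mathbf e\le C\delta^2/k.$$

The matrix $Q$ is traceless and $\mathbf e^*Q\mathbf e=-\langle Q\rangle$. In an orthonormal basis $(\mathbf e,\mathbf e_\perp)$, the second diagonal entry of $Q-\langle Q\rangle$ therefore vanishes. Since $\Gamma_f\ge0$,

$$\big|\operatorname{tr}\big((Q-\langle Q\rangle)\Gamma_f\big)\big|\le C|\psi|\sqrt{(\mathbf e^*\Gamma_f\mathbf e)\,\varrho_f}.$$

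By (11), $J_f-w\varrho_f=2\varrho_{(\lambda-\lambda_0)f}-\operatorname{tr}((Q-\langle Q\rangle)\Gamma_f)$. Each of $|\psi|$, $k$ and $\varrho$ is at most $CA$, so

$$k\,|J_f-w\varrho_f|\le C\delta A^{3/2}\sqrt{\varrho_{|f|}}.\tag{17}$$

Splitting $f$ into its positive and negative parts removes the sign condition.

### D. The soliton current

By (17), solitons with spectral parameter near $\lambda_0$ move with the density $k$. By (16), this density moves with average velocity $\lambda_0$. We combine the two facts with the choices

$$\delta=(\epsilon M)^{2/7},\qquad R=M/\delta^2,\qquad\text{so that}\qquad \epsilon R=\delta^{3/2},\quad \epsilon\le\delta^{7/2}.$$

In this subsection a bar denotes convolution in $x$ with $\zeta_R=R^{-1}\zeta(\cdot/R)$, where $\zeta\ge0$ is smooth, supported in $[-1,1]$, and has integral one. For $\epsilon x\in K$ the averaging window lies in $K'/\epsilon$.

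By (6), $\overline H\le C\delta^2$, and so $\overline{\sqrt H}\le C\delta$. Integration by parts and (14) give $|\overline{(\log k)_x}|\le C|\log\delta|/R$. The function $\kappa$ varies by $O(\epsilon R)$ over the window, and $A\le1+\sqrt H$. Averaging (16) therefore gives

$$\overline k=2\kappa+O(\sqrt\delta),\qquad \overline{kw}=2\kappa\lambda_0+O(\sqrt\delta).\tag{18}$$

Let $Z(s)=1_{s>0}-\int_{-\infty}^s\zeta_R$, which is bounded and supported in $[-R,R]$, and put $Y=Z*k$. By (6), (14) and (15),

$$|Y|\le CR,\qquad Y_x=k-\overline k,\qquad Y_t=-kw+\overline{kw}+O(\sqrt\delta).\tag{19}$$

Now let $f$ have scale one. A partition of unity splits it into $O(1/\delta)$ functions $f_i$ of scale $\delta$, supported in intervals $[\lambda_i-\delta,\lambda_i+\delta]\subset[-\Lambda,\Lambda]$ with bounded overlap. Let $\varrho^{(i)}$ be the density associated with the indicator of the $i$th interval, so that $\sum_i\varrho^{(i)}\le C\varrho$.

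For each $i$, form $k,w,\kappa,Y$ with $\lambda_0=\lambda_i$. By (19),

$$\begin{aligned}\partial_t(Y\varrho_{f_i})+\partial_x(YJ_{f_i})={}&k(J_{f_i}-w\varrho_{f_i})-\overline kJ_{f_i}+\overline{kw}\,\varrho_{f_i}\\&+Y(\partial_t\varrho_{f_i}+\partial_xJ_{f_i})+O(\sqrt\delta\,\varrho^{(i)}).\end{aligned}$$

We insert (11), (12), (17) and (18), together with $|\varrho_{f_i'}|\le C\varrho^{(i)}/\delta$ and $|\varrho_{(\lambda-\lambda_i)f_i}|\le C\delta\varrho^{(i)}$. The result is

$$2\kappa\,(J_{f_i}-\varrho_{\lambda f_i})=-\partial_t(Y\varrho_{f_i})-\partial_x(YJ_{f_i})+r_i,\tag{20}$$

$$|r_i|\le C\Big(\delta A^{3/2}\sqrt{\varrho^{(i)}}+\sqrt\delta\,A\varrho^{(i)}+\delta^3H\Big).$$

By Cauchy–Schwarz in $i$ and (9), $\sum_i|r_i|\le C\sqrt\delta\,H$.

Let $\chi(T,X)$ be supported in $X\in K$, and let $0\le T_2-T_1\le1$. Multiply (20) by $\epsilon\chi(\epsilon t,\epsilon x)/2\kappa$, integrate over $x$ and $T_1\le\epsilon t\le T_2$, and sum over $i$. After integration by parts, the derivative terms contribute $O(\epsilon RM\|\chi\|_{C^1})$, including the boundary terms in time. We conclude that

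$$\left|\int_{T_1}^{T_2}\!\!\int\chi(T,\epsilon x)\,(J_f-\varrho_{\lambda f})\,dx\,dT\right|\le C\|\chi\|_{C^1}M(\epsilon M)^{1/7}.\tag{21}$$

### E. The kinetic equation

Let $\mathcal L=\partial_T+\lambda\partial_X-\frac12V'(X)\partial_\lambda$. For $\varphi=\chi(T,X)f(\lambda)$, equation (12) with $\delta=1$ gives

$$\frac d{dT}\nu_T(\varphi)=\nu_T(\mathcal L\varphi)+\int\chi_X\,(J_f-\varrho_{\lambda f})\,dx+O(\epsilon M\|\chi\|_\infty).$$

A general test function, supported in a fixed compact subset of $\Omega$, reduces to such products by a partition of unity and a Fourier series in $\lambda$ multiplied by a fixed cutoff. The terms of the series satisfy

$$\sum_j\|\chi_j\|_{C^2}\|f_j\|_{C^{2\ell+4}}\le C\|\varphi\|_{C^p},\qquad p=2\ell+8.$$

Hence (21) gives

$$\left|\nu_{T_2}(\varphi)-\nu_{T_1}(\varphi)-\int_{T_1}^{T_2}\nu_T(\mathcal L\varphi)\,dT\right|\le C\|\varphi\|_{C^p}M(\epsilon M)^{1/7}.\tag{22}$$

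To iterate this estimate, we show that the derivatives of $S_T$ of order $j$ are $O((1+T)^{3j})$ on $\Omega$. For $\ell=1$ the flow is a rotation. For $\ell\ge2$ we use the scaling

$$S_T=D_aS_{a^{\ell-1}T}D_a^{-1},\qquad D_a(X,\lambda)=(aX,a^\ell\lambda).$$

Near a given point, take $a$ to be the larger of $(\lambda^2+V)^{1/2\ell}$ and $(1+T)^{-1/(\ell-1)}$. In the first case the rescaled point lies on the orbit $\lambda^2+V=1$, where action–angle variables bound the derivatives by $C(1+T)^j$. In the second case the rescaled point lies in $\overline\Omega$ and the rescaled time is at most one. The rescaling costs a factor $a^{-\ell j}\le(1+T)^{2j}$, which proves the claim.

Finally, apply (22) on successive unit intervals to the test function $s\mapsto\varphi\circ S_{T-s}$. It is annihilated by $\mathcal L$ and stays supported in one compact subset of $\Omega$. This proves the following theorem when $\epsilon M$ is small. Otherwise the theorem follows directly from $\varrho\le CA$ and (6).

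**Theorem 1.** *Let $\ell\ge1$, $p=2\ell+8$ and $q=3p+1$, and let $\mathcal K\subset\Omega$ be compact. There is a constant $C=C(\ell,\mathcal K)$ with the following property. If a solution of (1) has $E\le M$ with $1\le M\le1/\epsilon$, then for every smooth $\varphi$ supported in $\mathcal K$ and every $T\ge0$,*

$$\big|\nu_T(\varphi)-\nu_0(\varphi\circ S_T)\big|\le C(1+T)^q\,\|\varphi\|_{C^p}\,M(\epsilon M)^{1/7}.\tag{23}$$

Thus, whenever $\epsilon M\to0$, every limit of $\nu_T/M$ solves

$$\partial_T\nu+\lambda\,\partial_X\nu-\tfrac12V'(X)\,\partial_\lambda\nu=0\quad\text{in }\Omega.$$

For $\ell=1$ this is oscillation at $1/\sqrt2$ times the trap frequency.

## IV. SOLITON DYNAMICS

We apply Theorem 1 to two ways of generating solitons: imprinting their profiles on the condensate, and removing a barrier. In both cases $E$ stays bounded as $\epsilon\to0$. We first translate statements about $\nu_T$ into statements about $\psi$.

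### A. From the spectrum to the wave function

#### 1. Energy carried by bound states

For a constant $n>0$, let $u$ have finite energy

$$E_n(u)=\tfrac12\int\big(|u'|^2+(|u|^2-n)^2\big)\,dx.$$

The operator $L[u]^2$ is $-\partial^2+n$ plus a square-integrable potential. The spectrum of $L[u]$ in the gap $(-\sqrt n,\sqrt n)$ is therefore discrete, and it is simple because Wronskians are constant. We will show that the gap eigenvalues satisfy

$$E_n(u)\ge\tfrac43\sum_j(n-\lambda_j^2)^{3/2},\tag{24}$$

and that equality with a single eigenvalue forces $u$ to be a soliton. This is classical for rapidly decaying perturbations, by the trace formulas of the theory in [15]. We give a finite-energy proof by double commutation [22].

Let $\phi$ be an eigenfunction with eigenvalue $\lambda$, and put $\kappa=\sqrt{n-\lambda^2}$. The quantity $\phi^*\sigma_3\phi$ is constant, hence zero, so $\phi_1/\phi_2=e^{i\alpha}$ with $\alpha$ real. Put $a=\alpha'/2$ and $b=(\log|\phi|)'$. The eigenvalue equation gives $u=e^{i\alpha}(\lambda-a+ib)$. The energy density $h[u]$ is then given by

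$$2h[u]=(a'+2ab)^2+(b'+2\lambda a-2a^2)^2+(\kappa^2-b^2+2\lambda a-a^2)^2.$$

Let $I=\int_{-\infty}^x|\phi|^2$ and $k=I'/I$, so that $k'=k(2b-k)$. Define $\tilde u$ by replacing $b$ with $b-k$. The three brackets change by $-2ak$, $-k'$ and $k'$, respectively. Hence

$$\begin{aligned}h[u]-h[\tilde u]&=(a^2k)'+k'(b'-k'+b^2-\kappa^2)\\&=\big[k\,(a^2+b^2-bk+\tfrac13k^2-\kappa^2)\big]'.\end{aligned}$$

Near $\pm\infty$, removing the phase of $u$ turns the eigenvalue equation into an $L^2$ perturbation of a constant system with exponents $\pm\kappa$. By the Hartman–Wintner theorem [23], the direction of a decaying solution of such a system converges to the decaying eigenvector. Thus $a\to0$ and $b\to\mp\kappa$ as $x\to\pm\infty$. Also $k\to0$ at $+\infty$ and, by l'Hôpital's rule, $k\to2\kappa$ at $-\infty$. Integration gives

$$E_n(u)=E_n(\tilde u)+\tfrac43\kappa^3.\tag{25}$$

The new potential matrix is $Q-i[\sigma_3,\phi\phi^*]/I$. Substitution shows that $\tilde\phi=\phi/I$ solves $L[\tilde u]\tilde\phi=\lambda\tilde\phi$. If $G$ is an eigenfunction of $L[u]$ with another eigenvalue, then $G-\tilde\phi\int_{-\infty}^x\phi^*G$ solves the new equation with that eigenvalue. It lies in $L^2$ by Hardy's inequality in the variable $I$, and it vanishes only if $G$ is proportional to $\phi$. We may therefore iterate (25), which proves (24).

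If $E_n(u)=\frac43\kappa^3$, then $\tilde u$ is constant. Since $\tilde\phi$ decays at $+\infty$, the phase $\alpha$ is constant and $b-k=-\kappa$. Solving $k'=k(k-2\kappa)$ gives $b=-\kappa\tanh\kappa(x-x_0)$. Thus $u=u_{\kappa,\lambda}$ up to translation and phase.

#### 2. Limits of the soliton distribution

Let $\psi$ and $u$ be two potentials bounded by a fixed constant, and let $f$ be supported in $[-\Lambda',\Lambda']$. Then

$$|\varrho_f[\psi](x)-\varrho_f[u](x)|\le C\|f\|_{C^4}\int\frac{\sup_{|y-x|\le1+|s|}|\psi(y)-u(y)|}{(1+|s|)^3}\,ds.\tag{26}$$

Indeed, Duhamel's formula and finite propagation speed give this bound for $1_{[x-1,x]}(f(L[\psi])-f(L[u]))$, and likewise with $\lambda f$ in place of $f$. By (7) it holds for the difference of the maps $\Pi_f$. The same applies to the cutoff $g$, and $\Gamma_f=\Pi_f\Pi_g^*$.

Now take any sequence of states with $\epsilon\to0$ and $E\le M$, where $M$ is fixed. For each integer $r$, at most $rM$ of the intervals $[j,j+1]$, $j\in\mathbb Z$, in the region $|\epsilon x|\le1-1/r$ carry energy $1/r$ or more. Group those that stay at bounded distance from one another, and pass to a diagonal subsequence.

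This produces at most countably many centres $y_m$ with diverging mutual distances. Along the subsequence, $\epsilon y_m\to\hat X_m\in(-1,1)$ and $\psi(y_m+\cdot)\to u_m$ locally uniformly. Put $n_m=1-V(\hat X_m)$. By lower semicontinuity, for bounded continuous $\chi\ge0$,

$$\liminf\int\chi(\epsilon x)h\,dx\ge\sum_m\chi(\hat X_m)E_{n_m}(u_m).\tag{27}$$

Given $\gamma>0$, for small $\epsilon$ we have $H\le\gamma$ on $K/\epsilon$ outside windows of fixed size around finitely many centres. By (6) and (9), this outer region contributes at most $C\gamma M$ to $\int\varrho\,dx$. Inside each window, (26) shows that $\varrho_f$ converges boundedly to $\varrho_f[u_m]$. Enlarging the windows and letting $\gamma\to0$, we find

$$\nu\longrightarrow\sum_m\ \sum_{\lambda\text{ gap eigenvalue of }L[u_m]}\delta_{(\hat X_m,\lambda)}\tag{28}$$

against test functions compactly supported in $\Omega$.

### B. Multisoliton solutions for every $\ell$

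Choose $N$ points $(X_j^0,v_j^0)\in\Omega$ with distinct positions. Let $(X_j(T),v_j(T))$ be their orbits under (3). The numbers $\kappa_j=(1-V(X_j)-v_j^2)^{1/2}$ are constant in time.

Let $\vartheta$ be smooth, zero on $(-\infty,1]$ and one on $[2,\infty)$. The background $\eta=\sqrt n\,\vartheta(n/\epsilon)$ has energy $O(\epsilon|\log\epsilon|)$. We take

$$\psi(x,0)=\eta(x)\prod_{j=1}^N\frac{u_{\kappa_j,v_j^0}(x-X_j^0/\epsilon)}{\sqrt{1-V(X_j^0)}},\qquad\text{so that}\qquad E\to\tfrac43\sum_j\kappa_j^3.\tag{29}$$

Put $d_j=|x-X_j^0/\epsilon|$. On $K/\epsilon$ we have $H\le C(\epsilon^2+\sum_je^{-c'd_j})$ for some $c'>0$. By (9), the region where all $d_j\ge\epsilon^{-1/4}$ contributes $O(\epsilon^3)$ to $\nu_0$.

The state (29) differs from the $j$th soliton, multiplied by a constant phase, by at most $C\epsilon(1+d_j)$. By (26), their densities $\varrho_f$ differ by $O(\epsilon^{3/4}\|f\|_{C^4})$ where $d_j\le\epsilon^{-1/4}$. By (24), $v_j^0$ is the only gap eigenvalue of that soliton. Decomposing $\varphi$ into products as in Section III E gives

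$$\nu_0(\varphi)=\sum_j\varphi(X_j^0,v_j^0)+O(\epsilon^{1/2}\|\varphi\|_{C^p}).$$

Theorem 1 and the bound on the derivatives of $S_T$ now imply

$$\nu_T(\varphi)=\sum_j\varphi(X_j(T),v_j(T))+O\big((1+T)^q\epsilon^{1/7}\|\varphi\|_{C^p}\big).\tag{30}$$

Take any times $T=T(\epsilon)\le\epsilon^{-1/(8q)}$, so that the error in (30) tends to zero. From any sequence $\epsilon\to0$, extract a subsequence along which the points $(X_j(T),v_j(T))$ converge and (27) and (28) hold.

By (28) and (30), the gap eigenvalues of the profiles $u_m$, with their positions, are exactly the limits of these $N$ points, counted with multiplicity. By (24), (27) and conservation of energy,

$$\tfrac43\sum_j\kappa_j^3\le\sum_mE_{n_m}(u_m)\le\lim E=\tfrac43\sum_j\kappa_j^3.$$

Hence no energy lies outside the profiles, and each profile gives equality in (24). A profile with a single eigenvalue is therefore an exact soliton. Since the original sequence was arbitrary, we have proved the following.

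**Theorem 2.** *Let $\ell,N\ge1$, and let $\psi$ solve (1) with the data (29). For any times $0\le T(\epsilon)\le\epsilon^{-1/(8q)}$, the following hold as $\epsilon\to0$.*

*(i) All the energy is carried by the $N$ Newtonian trajectories: for bounded continuous $\chi$,*

$$\int\chi(\epsilon x)\,h(x,T/\epsilon)\,dx-\tfrac43\sum_j\kappa_j^3\,\chi(X_j(T))\to0.$$

*(ii) If the distance from $X_j(T)$ to the other $X_i(T)$ is bounded below, there are centres $x_j$ and phases $\alpha_j$ such that $\epsilon x_j-X_j(T)\to0$ and, locally uniformly in $y$,*

$$\psi(x_j+y,T/\epsilon)-e^{i\alpha_j}\big(\kappa_j\tanh\kappa_jy+iv_j(T)\big)\to0.$$

The separation in (ii) is required only at the time of observation. Each soliton thus recovers its profile, with the same $\kappa_j$, after all the earlier collisions and turning points.

### C. Solitons released by a barrier

#### 1. Number of solitons

Following [4], add a barrier $V_b(x)=V_0e^{-x^2/\sigma^2}$. We keep $V_0,\sigma>0$ fixed in the units of (1). The initial state is the ground state, namely the nonnegative minimizer of $E+\int V_b|\psi|^2$, and the barrier is removed at $t=0$.

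Let $u$ be the nonnegative minimizer of $E_1(u)+\int V_bu^2$. It exists by the direct method and is unique because the functional is strictly convex in $u^2$. Truncation at one and the Euler–Lagrange equation show that $0<u\le1$, that $u\not\equiv1$, and that $1-u$ and $u'$ decay exponentially.

The trial state $\eta u$ shows that the trapped minimum exceeds the untrapped one by at most $o(1)$. By lower semicontinuity, the ground states converge to $u$ locally uniformly, and no energy remains elsewhere. By (28), $\nu_0$ converges to the sum of $\delta_{(0,\lambda)}$ over the gap eigenvalues of $L[u]$.

Since $u$ is real, $\sigma_2$ anticommutes with $L[u]$, and $L[u]^2=-\partial^2+u^2+\sigma_2u'$. Zero is not an eigenvalue, because $\exp(\pm\int^xu)\notin L^2$. The gap eigenvalues therefore form pairs $\pm\lambda_j$, where the $\lambda_j^2\in(0,1)$ are the eigenvalues below one of

$$-\partial_x^2+u^2+u'.\tag{31}$$

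Their number $N_b$ is finite by the exponential decay. It is at least one, because $\int(u^2-1+u')\,dx<0$ and a one-dimensional potential with negative integral has a bound state. Pair creation without threshold is known for uniform backgrounds [24], and such eigenvalues have been used formally for trapped soliton trains [25].

#### 2. Impact of the trap shape

The orbit of (3) through $(0,\lambda)$, with $0<\lambda<1$, satisfies $\dot X^2+X^{2\ell}=\lambda^2$. As in the quasiparticle theory of [7], its period is

$$\mathcal T_\ell(\lambda)=4\sqrt\pi\,\frac{\Gamma(1+s)}{\Gamma(\frac12+s)}\,\lambda^{2s-1},\qquad s=\frac1{2\ell}.\tag{32}$$

The two members of a pair $\pm\lambda$ meet at the centre every half period.

For $\ell=1$ the orbits are $\pm\lambda_j\sin T$, and they meet only at $X=0$. For $\ell\ge2$ the period decreases with $\lambda$. Of two solitons launched to the same side, the faster one starts ahead but returns to the centre first, so they cross at some $X\ne0$.

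With $\Psi$ the digamma function,

$$\partial_s\log\mathcal T_\ell=\Psi(1+s)-\Psi(\tfrac12+s)+2\log\lambda.$$

On $0\le s\le\frac12$, the digamma difference decreases strictly from $2\log2$ to $2-2\log2$. For $0<s<\frac12$, the derivative is therefore negative if $\lambda\le\frac12$ and positive if $\lambda\ge2/e$. If $\lambda>\frac12$, it is positive for small $s$.

Combining these facts with Theorem 1, (24), (27) and (28) gives our last result.

**Theorem 3.** *After removal of the barrier, for every $\ell\ge1$ and every fixed $T\ge0$,*

$$\nu_T\longrightarrow\sum_{j=1}^{N_b}\big(\delta_{S_T(0,\lambda_j)}+\delta_{S_T(0,-\lambda_j)}\big)\quad\text{in }\Omega\text{ as }\epsilon\to0.$$

*In the limit, each of these points carries a concentrated energy of at least $\frac43(1-\lambda_j^2)^{3/2}$. Moreover:*

*(i) At fixed chemical potential, the number $2N_b\ge2$ and the speeds $\lambda_j$ are given by (31) and do not depend on $\ell$ or $U_z$.*

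*(ii) The trajectories cross away from the centre if and only if $\ell\ge2$ and $N_b\ge2$.*

*(iii) At fixed $\mu$ and $R_{TF}$, the collision rate $2/\mathcal T_\ell(\lambda_j)$ of a pair decreases over all $\ell\ge1$ if and only if $\lambda_j\le\frac12$. It increases over all $\ell\ge1$ if $\lambda_j\ge2/e$.*

Parts (i) and (ii) establish two observations of [4] in this limit. Part (iii) gives the exact range of the third: the collision rate of a pair falls monotonically with $\ell$ precisely when the pair is launched at no more than half the central sound speed.

## V. CONCLUSION

We have proved that dark solitons in the traps $U_zz^{2\ell}$ obey $2m\ddot z=-V_{1D}'(z)$ in the Thomas–Fermi limit. In kinetic form, the law holds throughout the regime $\epsilon M\to0$, with no assumption on the separation of the solitons or on the accompanying sound. It yields asymptotic multisoliton solutions for every $\ell$, and it determines the number and trajectories of the solitons released by a narrow barrier.

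Our results concern the repulsive one-dimensional equation. They do not give exact formulas at fixed $\epsilon$, and they do not settle the two-dimensional problem posed in [4]. When sound carries energy of order one, we track the bound states and their concentrated energy, but we do not prove that each keeps an exact $\tanh$ profile. The exponents in (23) have not been optimized. A natural next problem is the dense gas, $M\sim1/\epsilon$, where accumulated collision shifts should change the velocity at leading order.

**Data availability statement.** This work is analytical, and no data were generated.
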